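\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bigO}{\mathcal{O}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\gf}{\gamma^{\mathrm{LP}}}
\newcommand{\cov}{\mathrm{cov}}
\newcommand{\first}{\mathrm{first}}

\title{String Attractors: Constant-Factor Approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An attractor of a string $S$ of length $n$ is a set of positions that meets some occurrence of every substring. Its minimum size is a standard measure of repetitiveness and is NP-hard to compute. Kempa, Policriti, Prezza, and Rotenberg reduced the problem to a compact set-cover instance, from which they obtained an $\bigO(\log n)$-approximation. The worst-case ratio has remained logarithmic since.

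We give a stronger reduction, whose target is solvable in polynomial time. After solving the linear relaxation of the set-cover instance, we round it by computing minimum chain covers of partial orders, and we lose only a constant factor. This gives a deterministic polynomial-time $\bigO(1)$-approximation of the minimum attractor on any alphabet. In particular, the problem is in APX and its linear relaxation has bounded integrality gap. Finally, we consider $k$-attractors, which need only meet the substrings of length at most $k$. We compute one that is at most a constant times larger than the minimum $5k$-attractor.
\end{abstract}

\section{Introduction}

Dictionary compressors shorten a text by replacing repeated substrings with references. Kempa and Prezza~\cite{KP18} showed that Lempel--Ziv parsings, grammars, macro schemes, and the run-length Burrows--Wheeler transform all yield the same kind of object: a small set of positions, called a \emph{string attractor}, that meets some occurrence of every substring. The size $\gamma^*$ of a minimum attractor is therefore an asymptotic lower bound for all these compressors. Conversely, any attractor can be turned into a compressed data structure, and smaller attractors give smaller structures.

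It is thus natural to ask how close to $\gamma^*$ one can get in polynomial time. Computing $\gamma^*$ is NP-hard~\cite{KP18}. The variant restricted to substrings of length at most $k$ is APX-hard for $k\geq3$~\cite{KP18} and also for $k=2$~\cite{FW24}. Two approaches to approximation are known.

The first views the problem as set cover, which gives ratio $\bigO(\log k)$~\cite{KP18}, that is, $\bigO(\log n)$ for the full problem. The main theorem of Kempa, Policriti, Prezza, and Rotenberg~\cite{KPPR18} shrinks the universe of this instance to the edges of the suffix tree. Bannai et al.~\cite{BGIKKN22} pass a pruned instance to a MAX-SAT solver. These refinements make the instance smaller but do not improve the ratio achievable in polynomial time.

The second approach uses the substring complexity $\delta=\max_k d_k/k$, where $d_k$ counts the distinct substrings of length $k$. One has $\delta\leq\gamma^*$, and the Lempel--Ziv parsing gives an attractor of size $\bigO(\delta\log(n/\delta))$~\cite{RRRS13,KNP23}. Some strings have $\gamma^*=\Omega(\delta\log(n/\delta))$~\cite{KNP23}, so $\delta$ cannot certify a sublogarithmic ratio. To our knowledge, no polynomial-time $o(\log n)$-approximation was known.

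In this paper we obtain a constant ratio. We reduce the problem to covering partial orders by chains, which can be done optimally with bipartite matching. The elements of our orders are substrings with a marked window, and a single position hits all the windows of a chain. Hence one position can be reused at many length scales. The main task is to choose the windows so that every antichain is small, and for this we use an optimal fractional solution of the set-cover instance.

Section~\ref{sec:notation} fixes the notation and Section~\ref{sec:results} states the results. Section~\ref{sec:reduction} presents the reduction and derives the main theorem from a rounding lemma, which we prove in Section~\ref{sec:light}. Section~\ref{sec:k} treats $k$-attractors. Two proofs based on periodicity are given in the Appendix.

\subsection{Notation and definitions}\label{sec:notation}

The input is a string $S[1..n]$ over an ordered alphabet. We write $[i..j]$, $(i..j]$, and $[i..j)$ for closed and half-open intervals of integers. An \emph{occurrence} of a nonempty string $y$ is an interval $I$ with $S[I]=y$. Once an occurrence is fixed, we use the same letter for the string and the interval. An integer $d$ is a \emph{shift} of $I$ if $I+d$ is an occurrence of the same string. Let $\cov(y)$ be the union of all occurrences of $y$. A set of positions \emph{covers} $y$ if it meets $\cov(y)$.

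\begin{definition}[$k$-attractor~\cite{KP18}]
A \emph{$k$-attractor} is a set of positions that covers all substrings of length at most $k$. Its minimum size is $\gamma^*_k$.
\end{definition}

\begin{definition}[Fractional $k$-attractor]
A \emph{fractional $k$-attractor} is a vector $x\in\mathbb{Q}_{\geq0}^n$ such that $\sum_{p\in\cov(y)}x_p\geq1$ for all substrings $y$ of length at most $k$. Its size is $|x|=\sum_px_p$, and the minimum size is $\gf_k$.
\end{definition}

We omit $k$ when $k\geq n$. Clearly $1\leq\gf_k\leq\gamma^*_k$. An optimal $x$ is the solution of a linear program with $\bigO(n^2)$ constraints, so it can be found in polynomial time.

We use the following classical facts.
\begin{itemize}
\item The \emph{width} of a finite partial order is the size of its largest antichain. An order of width $t$ can be partitioned into $t$ chains~\cite{Dil50}, in polynomial time~\cite{Ful56}.
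\item A string with periods $\pi,\pi'$ and length at least $\pi+\pi'$ has period $\gcd(\pi,\pi')$~\cite{FW65}.
\item If a list contains more than $tB$ intervals and no point lies in more than $B$ of them, then some $t+1$ of them are pairwise disjoint. Indeed, otherwise $t$ points would pierce them all.
\end{itemize}

\subsection{Overview of the contributions}\label{sec:results}

Our main result is the following.

\begin{theorem}\label{th:main}
There are an absolute constant $C$ and a deterministic polynomial-time algorithm that, given any string, computes an attractor of size at most $C\gf\leq C\gamma^*$.
\end{theorem}

\begin{corollary}
The minimum attractor problem is in APX.
\end{corollary}

The set-cover instance of~\cite{KPPR18} arises from our covering program by deleting implied constraints and duplicate variables. Its linear relaxation therefore has the same optimum, and we obtain:

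\begin{corollary}
For $k=n$, the set-cover instance of~\cite{KPPR18} has integrality gap $\bigO(1)$. That is, $\gamma^*=\Theta(\gf)$.
\end{corollary}

Theorem~\ref{th:k} extends the result: for every $k$ we compute a $k$-attractor of size $\bigO(\gamma^*_{5k})$, with a constant independent of $k$. We do not obtain a constant ratio with respect to $\gamma^*_k$ itself. We have optimized neither the running time nor the constant. Our proof gives $C<10^{26}$, so the improvement is asymptotic and not a practical one.

Some ingredients are borrowed. The covering formulation is from~\cite{KP18,KPPR18}. Applying Dilworth's theorem to nested pairs of sets is in the spirit of Frank and Jord\'an~\cite{FJ95}. Lemma~\ref{lem:order} uses minimizers~\cite{SWA03} and treats periodic regions separately, as is done for synchronizing sets~\cite{KK19}. The count of leftmost occurrences in Section~\ref{sec:k} follows~\cite{RRRS13,KNP23}.

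\section{A reduction to chain cover}\label{sec:reduction}

We begin with the partial order that is the target of the reduction.

\begin{definition}[Request]
A \emph{request} is a pair $(H,W)$, where the \emph{hull} $H$ is a substring of $S$ and the \emph{window} $W$ is a nonempty interval of positions of $H$. It \emph{serves} $y$ if some occurrence of $y$ in $H$ contains $W$. We write $(H,W)\preceq(H',W')$ if some occurrence of $H$ in $H'$ maps $W$ into $W'$.
\end{definition}

\begin{lemma}\label{lem:chains}
Given a set of requests of width $t$ under $\preceq$, we can compute in polynomial time at most $t$ positions that cover all the strings it serves.
\end{lemma}
\begin{proof}
Partition the set into $t$ chains. For each chain, embed every hull in the next one as in the definition of $\preceq$, and embed the last hull in $S$. The windows become nested. A position of the innermost window lies in all of them, so it covers every string served by the chain.
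\end{proof}

The algorithm works in rounds. The strings still uncovered after a round have a simple structure.

\begin{definition}[Closed family]
A set $\Y$ of substrings is \emph{closed} if the union of any two intersecting occurrences of members of $\Y$ is an occurrence of a member of $\Y$.
\end{definition}

\begin{lemma}\label{lem:closed}
If $\Y$ is closed, then so is the set of its members not covered by a given $\Gamma\subseteq[1..n]$.
\end{lemma}
\begin{proof}
If $\Gamma$ meets an occurrence $(I\cup J)+d$ of the union, then it meets $I+d$ or $J+d$.
\end{proof}

Next, we record where a vector $x\in\mathbb{Q}^n_{\geq0}$ puts its weight inside a substring.

\begin{definition}[Mass]
A \emph{token} of an interval $I$ is a pair $(d,t)$, where $d$ is a shift of $I$ and $t\in I$. Its weight is $x_{t+d}$. Let $\mu_I(J)$ be the total weight of the tokens of $I$ with $t\in J$. The \emph{mass} of $I$ is $\mu(I)=\mu_I(I)$.
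\end{definition}

Up to translation, $\mu_I$ depends only on the string $S[I]$. Moreover $\mu(y)\geq\sum_{p\in\cov(y)}x_p$. If $I\subseteq U$, every shift of $U$ is a shift of $I$, and so
\begin{equation}\label{eq:mono}
\mu_U(J)\leq\mu_I(J)\qquad\text{for }J\subseteq I\subseteq U.
\end{equation}
We will use this inequality constantly.

The mass counts a position once for each occurrence that contains it. Strings that overlap themselves many times therefore need separate treatment.

\begin{definition}[Sliding string]
A substring is \emph{sliding} if ten of its occurrences share a position.
\end{definition}

\begin{lemma}\label{lem:sliding}
Given a fractional $2k$-attractor $x$, we can compute in polynomial time at most $10|x|$ positions that cover all sliding strings of length at most $k$.
\end{lemma}

The proof is in the Appendix. The next lemma is the heart of the paper and is proved in Section~\ref{sec:light}. From now on, $\eps=10^{-6}$.

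\begin{lemma}\label{lem:light}
Let $x\in\mathbb{Q}^n_{\geq0}$, and let $\Y$ be a closed family of non-sliding strings, each of mass at least $1$. Call $y\in\Y$ \emph{light} if $\mu(y)\leq1+\eps$. We can compute in polynomial time $\bigO(|x|)$ positions that cover all light strings.
\end{lemma}

Once the light strings are covered, $x$ can be scaled down. The costs of the rounds then form a geometric series.

\begin{lemma}\label{lem:all}
Under the assumptions of Lemma~\ref{lem:light}, we can compute in polynomial time $\bigO(|x|)$ positions that cover all of $\Y$.
\end{lemma}
\begin{proof}
While $\Y\neq\emptyset$, do the following:
\begin{enumerate}
\item Cover the light strings using Lemma~\ref{lem:light}.
\item Delete all covered strings from $\Y$.
\item Replace $x$ by $x/(1+\eps)$.
\end{enumerate}

\noindent\textbf{Correctness.} After step 2, the family is closed by Lemma~\ref{lem:closed} and all its members have mass greater than $1+\eps$. The assumptions of Lemma~\ref{lem:light} thus hold again after step 3. The number of positions chosen is $\sum_{i\geq0}\bigO(|x|(1+\eps)^{-i})=\bigO(|x|)$.

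\smallskip\noindent\textbf{Complexity.} A non-sliding string has mass at most $9|x|$. Hence $\Y$ is empty as soon as the current vector has size below $1/9$, which takes $\bigO(\log(2+|x|))$ rounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Compute a fractional attractor $x$ of size $\gf$, and cover all sliding strings using Lemma~\ref{lem:sliding} with $k=n$. The uncovered substrings are non-sliding, have mass at least $1$, and form a closed family by Lemma~\ref{lem:closed}. Cover them using Lemma~\ref{lem:all}.
\end{proof}

\section{Covering the light strings}\label{sec:light}

In this section we prove Lemma~\ref{lem:light}, so we fix $x$ and $\Y$ as in its statement. We (i) order the light strings, (ii) group them greedily and turn each group into a chain of requests, (iii) show that the groups have bounded overlap, and (iv) deduce that the requests have width $\bigO(|x|)$.

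\subsection{Ordering the strings}

\begin{definition}[Extension]
The \emph{extension} $K(y)$ of a light string $y$ is a longest $K\in\Y$ that has $y$ as a prefix and satisfies $\mu_K(K\setminus y)\leq4\eps$. Ties are broken arbitrarily.
\end{definition}

The extension exists because $y$ itself qualifies. By~\eqref{eq:mono}, $\mu(K(y))\leq1+5\eps$.

Call two intersecting occurrences $y,y'$ of light strings \emph{close} if $\mu_{y\cup y'}(y\cap y')\geq1-44\eps$. Of two close strings, we would like to process first the one whose extension ends further to the right. These preferences may be cyclic, since a string has many occurrences. The following lemma, proved in the Appendix, gives a sufficient substitute.

\begin{lemma}\label{lem:order}
In polynomial time we can partition the light strings into $\bigO(1)$ classes and order each class so that the following holds, possibly after reversing $S$, $x$, and $\Y$ for that class. Let $y_1,\dots,y_{11}$ be distinct strings of the class, listed in order. Let $[s_i..g_i]$ be occurrences of $K(y_i)$ whose prefixes $y_i$ are pairwise close. Then $g_1,\dots,g_{11}$ is not strictly increasing.
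\end{lemma}

When a class is reversed, its extensions are taken after the reversal. Lemma~\ref{lem:light} is invariant under reversal, so it suffices to cover one class with $\bigO(|x|)$ positions. We fix a class for the rest of the section.

\subsection{Building the requests}

For $J\subseteq[1..g]$, define
\[
a_g(J)=\sum_{t\in J}\mu_{[t..g]}(\{t\}).
\]
The term for $t$ is the total weight of the positions at which an occurrence of $S[t..g]$ starts, whatever precedes it. By~\eqref{eq:mono},
\begin{equation}\label{eq:a}
\mu_{[s..g]}(J)\leq a_g(J)\leq a_{g'}(J)\qquad\text{for }J\subseteq[1..g']\text{ and }g'\leq g.
\end{equation}

\begin{definition}[Anchor]
Let $y=[s..e]$ be light, with extension $K=[s..g]$. The \emph{anchor} created by $y$ is the string $K$ with two marked positions:
\begin{itemize}
\item the smallest $\ell\geq s$ such that $a_g([s..\ell])>\eps$, and
\item the largest $r\leq g$ such that $\mu_K([r..g])>20\eps$.
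\end{itemize}
\end{definition}

The offsets of $\ell$ and $r$ in $K$ do not depend on the occurrence. We have $\ell\leq r$ because $a_g([s..r])\geq\mu_K([s..r])\geq1-20\eps$. We have $r\leq e$ because $\mu_K((e..g])\leq4\eps$.

\begin{definition}[Fitting]\label{def:fit}
A light string $y$ \emph{fits} an anchor $(K,\ell,r)$ if there are occurrences $K=[s..g]$ and $y=[b..e]$ in $S$ such that
\[
\text{(i) } b\leq\ell,\qquad
\text{(ii) } r\leq e,\qquad
\text{(iii) } a_g([b..s))\leq\eps,\qquad
\text{(iv) } b+|K(y)|-1\leq g.
\]
\end{definition}

Condition (iii) is vacuous when $b\geq s$, and (iv) implies $e\leq g$. Every light string fits the anchor it creates.

We scan the class in order. If the current string fits no existing anchor, it creates one. In either case it becomes a \emph{member} of one anchor that it fits, and we record its position relative to $K$. When the scan is over, the members of each anchor lie in a common substring of $S$:

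\begin{lemma}\label{lem:frame}
Each anchor $K=[s..g]$ is a suffix of a string $F=[f..g]\in\Y$, called its \emph{frame}, that contains all its members at their recorded positions and satisfies:
\begin{itemize}
\item[\rm(F1)] $a_g([f..s))\leq\eps$ and $\mu_F([f..\ell))\leq2\eps$;
\item[\rm(F2)] $\mu_F((r..g])\leq20\eps$ and $\mu_F([r..g])>14\eps$;
\item[\rm(F3)] $\mu(F)\leq1+6\eps$ and $\mu_F([\ell..r])\geq1-22\eps$.
\end{itemize}
\end{lemma}
\begin{proof}
For a member $y$, the string $U=y\cup K$ belongs to $\Y$ and has $K$ as a suffix. By (iii) and~\eqref{eq:a}, $\mu_U(K)\geq1-\eps$. Suppose that neither of two such strings is a suffix of the other. Then no occurrence of $K$ extends to both, so $\mu(K)\geq2-2\eps$, a contradiction. Hence all these strings are suffixes of the longest one, which we take as $F$.

Property (F1) follows from (iii), the minimality of $\ell$, and~\eqref{eq:a}. The maximality of $r$ gives $\mu_F((r..g])\leq20\eps$. In passing from $\mu_K$ to $\mu_F$, the positions of $K$ lose at most $(1+5\eps)-(1-\eps)=6\eps$ in total, so $\mu_F([r..g])>14\eps$. Finally, $1\leq\mu(F)\leq\mu(K)+\eps$, and together with the previous bounds this gives (F3).
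\end{proof}

We now create one request per member. Let $y=[b..e]$ be a member of an anchor, viewed inside its frame. Let $h$ be the leftmost start among the members of this anchor that end at or before $e$. The request of $y$ has
\[
\text{hull } H=[h..e]\qquad\text{and window } [\ell..e].
\]
It serves $y$, since $h\leq b\leq\ell$. The hull is a union of two members, so $\mu(H)\leq2(1+\eps)<3$. As $e$ grows, $h$ can only decrease, so the requests of one anchor form a chain.

\subsection{Bounding the overlap}

For an occurrence of a frame, call $[f..\ell]$ its \emph{left margin} and $[r..g]$ its \emph{right margin}. Let $B=1440$.

\begin{lemma}\label{lem:overlap}
For any positions $u,v$, at most $B$ pairs (anchor, occurrence of its frame) have $u$ in the left margin and $v$ in the right margin.
\end{lemma}
\begin{proof}
Suppose there are more. Frames are not sliding, so each anchor appears in at most nine pairs. We can thus choose $161$ pairs with distinct anchors. List them in order of creation. Let $F_i=[f_i..g_i]$ be the frames, and let $K_i=[s_i..g_i]$ and $y_i=[s_i..e_i]$ be the anchors and their creators inside them.

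Consider $U=F_i\cup F_j$, which belongs to $\Y$. The left margins share $u$, so together they contain all positions of $U$ before $\max(\ell_i,\ell_j)$. These positions have $\mu_U$-mass at most $4\eps$, by (F1) and~\eqref{eq:mono}. Likewise, the positions after $\min(r_i,r_j)$ have $\mu_U$-mass at most $40\eps$. All other positions lie in $y_i\cap y_j$, so $y_i$ and $y_j$ are close.

By Lemma~\ref{lem:order}, the sequence $(g_i)$ has no strictly increasing subsequence of length $11$. By the Erd\H{o}s--Szekeres theorem, it has a non-increasing subsequence of length $17$. Take $i<j$ in this subsequence. The string $y_j$ did not fit anchor $i$, although condition (iv) holds for these occurrences. Colour the pair $(i,j)$ with one of the conditions (i)--(iii) that fails. Every $3$-colouring of the pairs of $17$ elements has a monochromatic triangle. Renumber its elements $1,2,3$ in order of creation, so that $g_1\geq g_2\geq g_3$.

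\smallskip\noindent\textbf{Condition (i) fails.} Then $f_3\leq u\leq\ell_1<s_2\leq\ell_2<s_3$. By~\eqref{eq:a},
\[
a_{g_3}([f_3..s_3))\geq a_{g_2}([s_2..\ell_2])>\eps,
\]
which contradicts (F1).

\smallskip\noindent\textbf{Condition (ii) fails.} Then $e_3<r_2\leq e_2<r_1\leq v\leq g_3$. The interval $U=F_2\cup F_3$ ends at $g_2$, and we bound its mass in four parts:
\begin{itemize}
\item The positions before $\ell_2$ carry at most $4\eps$, as shown above.
\item The part $[\ell_2..r_2)$ carries at most $\mu(K_2)-\mu_{K_2}([r_2..g_2])<1-15\eps$.
\item The part $[r_2..e_2]$ lies in $K_3\setminus y_3$, so it carries at most $4\eps$.
\item The part $(e_2..g_2]=K_2\setminus y_2$ carries at most $4\eps$.
\end{itemize}
Hence $\mu(U)<1$, which contradicts $U\in\Y$.

\smallskip\noindent\textbf{Condition (iii) fails.} From $a_{g_1}([s_2..s_1))>\eps$ and (F1) we get $s_2<f_1$. From $a_{g_3}([s_3..s_2))\geq a_{g_2}([s_3..s_2))>\eps$ we get $\ell_3<s_2$. Thus $u\leq\ell_3<s_2<f_1\leq u$, a contradiction.
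\end{proof}

\subsection{Bounding the width}

Fix an antichain $A$ of requests. For each request of $A$, fix a member that produced it. These members belong to distinct anchors, because each anchor produces a chain. In this subsection, \emph{hull} always means the hull of a request of $A$.

A \emph{placement} is a request of $A$ together with an occurrence of its frame. It determines positions
\[
f\leq h\leq\ell\leq r\leq e\leq g,
\]
as well as occurrences of the anchor $[s..g]$ and of the member. We call $e$ the \emph{end} of the placement. A hull that occurs inside a window makes the two requests comparable, so:
\begin{equation}\label{eq:anti}
\text{for every placement, no hull occurs within $(\ell..e]$ or within $[\ell..e)$.}
\end{equation}

A placement is \emph{active at $p$} if $p\in[\ell..e]$. Let $n_p$ be the number of placements active at $p$. By (F3),
\begin{equation}\label{eq:count}
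\sum_px_pn_p=\sum_{\text{requests of }A}\mu_F([\ell..e])\geq0.9\,|A|.
\end{equation}
To bound the left-hand side, we distinguish two kinds of active placements. Let $N=20B$.

\begin{definition}[Short placement]
A placement active at $p$ is \emph{short at $p$} if some placement active at $p$ ends after $g$, and fewer than $N$ placements active at $p$ end in $(e..g]$. Let $n'_p$ be the number of placements short at $p$.
\end{definition}

We first count the placements that are not short. To do so, we let every position of $S$ pay for the first hull that follows it.

\begin{lemma}\label{lem:long}
$\sum_px_p(n_p-n'_p)\leq0.1\sum_px_pn_p+\bigO(|x|)$.
\end{lemma}
\begin{proof}
Among the occurrences of hulls within $[q..n]$, if there are any, let $\first(q)$ be the one that ends first, breaking ties in favour of the shortest. For a hull $H$, let $w(H)$ be the sum of $x_q$ over all $q$ such that $\first(q)$ is an occurrence of $H$. We also write $w(O)=w(H)$ for every occurrence $O$ of $H$. Clearly $\sum_Hw(H)\leq|x|$.

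Fix $p$. Sort the placements active at $p$ by their ends, and cut the list into blocks of size $N$, the last one possibly smaller. Call a block \emph{rich} if more than $2B$ of its placements are not short at $p$. If there are $R_p$ rich blocks, then
\begin{equation}\label{eq:rich}
n_p-n'_p\leq NR_p+2B(n_p/N+1)=NR_p+0.1\,n_p+2B.
\end{equation}

Consider a rich block, and let $E^-$ and $E^+$ be its smallest and largest ends. A placement of the block with $g<E^+$ is short, because all active placements ending in $(e..g]$ are other elements of the same block. So each non-short placement of the block satisfies $r\leq e\leq E^+\leq g$. By Lemma~\ref{lem:overlap} with $v=E^+$, three of them have pairwise disjoint left margins. Number them $1,2,3$ from left to right.

Let $t\in[s_2..\ell_2]$. The hull $[h_3..e_3]$ starts after $t$, so $\first(t)$ exists and ends at or before $e_3$. Since $t>\ell_1$, property~\eqref{eq:anti} for placement $1$ shows that $\first(t)$ ends after $e_1$. The same property for placement $3$ shows that it starts at or before $\ell_3$. As $\ell_3\leq p\leq e_1$, we conclude that $\first(t)$ contains $p$ and ends in $(E^-..E^+]$.

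Since $e_3\leq g_2$, we have $\first(t+d)=\first(t)+d$ for every shift $d$ of $[t..g_2]$. Fix an occurrence $O$ and consider the pairs $(d,t)$ of this kind with $\first(t)=O$. They give distinct positions $q=t+d$, because $\first(q)=O+d$ determines $d$. Their contribution to $a_{g_2}([s_2..\ell_2])$ is therefore at most $w(O)$. But $a_{g_2}([s_2..\ell_2])>\eps$. Hence the occurrences $O$ of hulls that contain $p$ and end in $(E^-..E^+]$ satisfy $\sum_O w(O)>\eps$.

The ranges $(E^-..E^+]$ of different blocks are disjoint, so $\eps R_p\leq\sum_{O\ni p}w(O)$. Summing over $p$,
\[
\eps\sum_px_pR_p\leq\sum_Hw(H)\,\mu(H)\leq3|x|.
\]
The claim now follows from~\eqref{eq:rich}.
\end{proof}

Short placements are instead charged to the weight at the right end of their frames.

\begin{lemma}\label{lem:short}
$\sum_px_pn'_p\leq0.5\,|A|+\bigO(|x|)$.
\end{lemma}
\begin{proof}
Given a placement with frame $F$, call a token $(d,t)$ of $F$ \emph{short} if the placement translated by $d$ is short at $t+d$. The total weight of the short tokens depends only on the request, and these totals add up to $\sum_px_pn'_p$. Call the request \emph{bad} if its total exceeds $1/2$. Every total is at most $\mu(F)<2$, so it suffices to show that $\bigO(|x|)$ requests are bad.

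The \emph{tail} of a placement is the set of $t\in F$ with $\mu_F((t..g])\leq\eps$. It has $\mu_F$-mass greater than $\eps$, and by (F2) it lies in the right margin. We claim that each position $q$ lies in the tails of at most $4NB$ placements of bad requests. Multiplying by $x_q$ and summing then bounds the number of bad requests by $4NB|x|/\eps$.

Suppose that the claim fails at $q$. Then more than $2NB$ of these placements have $e<q$, or more than $2NB$ have $e\geq q$. By Lemma~\ref{lem:overlap} with $v=q$, this group contains $2N+1$ placements with pairwise disjoint left margins. Number them $0,\dots,2N$ from left to right, and let $y_0,\dots,y_{2N}$ be their members. Fix $i\geq1$. We first show that
\begin{equation}\label{eq:ends}
e_0<e_i\leq g_0.
\end{equation}
The first inequality follows from $h_i>\ell_0$ and~\eqref{eq:anti}. The second is immediate in the group with $e<q$, since $q\leq g_0$. In the other group, both $y_0$ and $y_i$ contain $q$. By (F1) and the definition of the tail,
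\[
\mu_{y_i}([\ell_i..q])\geq\mu_{F_i}([\ell_i..q])\geq1-3\eps.
\]
As $y_i$ is light, $\mu_{y_i}((q..e_i])\leq4\eps$. So $y_0\cup y_i$ belongs to $\Y$, has $y_0$ as a prefix, and carries mass at most $4\eps$ after that prefix. It is therefore no longer than $K(y_0)$, and condition (iv) gives $e_i\leq g_0$. This proves~\eqref{eq:ends}.

Now let $(d,t)$ be a short token of $F_0$. Some placement active at $t+d$ ends after $g_0+d$. By~\eqref{eq:anti}, no hull occurs within $[t..g_0]+d$, and hence none occurs within $[t..g_0]$. With~\eqref{eq:ends}, this gives $f_i\leq h_i<t\leq e_0<e_i$. Let $U=F_0\cup F_i$, which belongs to $\Y$. If $d$ is a shift of $U$ and $t\geq\ell_i$, then placement $i$ translated by $d$ is active at $t+d$ and ends in $(e_0..g_0]+d$. In this case we say that the token \emph{sees} $i$.

Few short tokens fail to see $i$. Since $U\setminus F_0\subseteq(q..g_i]$, we have $\mu_U(F_0)\geq1-\eps$. By (F3), the tokens of $F_0$ that are not tokens of $U$ weigh at most $7\eps$. By (F1), the tokens of $U$ with $t\in[f_i..\ell_i)$ weigh at most $2\eps$. So the short tokens that do not see $i$ weigh at most $9\eps$, out of a total greater than $1/2$.

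By averaging, some short token sees at least $2N(1-18\eps)>N$ indices $i$. This contradicts the definition of a short placement.
\end{proof}

We can now complete the proof of the rounding lemma.

\begin{proof}[Proof of Lemma~\ref{lem:light}]
For each class of Lemma~\ref{lem:order}, build the requests and apply Lemma~\ref{lem:chains}.

\smallskip\noindent\textbf{Correctness.} Every light string is served by its request, so it is covered. For any antichain $A$, inequality~\eqref{eq:count} and Lemmas~\ref{lem:long} and~\ref{lem:short} give
\[
0.81\,|A|\leq0.9\sum_px_pn_p\leq0.5\,|A|+\bigO(|x|).
\]
Hence the requests of each of the $\bigO(1)$ classes have width $\bigO(|x|)$.

\smallskip\noindent\textbf{Complexity.} There are $\bigO(n^2)$ intervals. Masses, extensions, anchors, and the conditions of Definition~\ref{def:fit} can all be evaluated in polynomial time by enumerating intervals and their shifts.
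\end{proof}

\section{$k$-attractors}\label{sec:k}

The substrings of length at most $k$ need not form a closed family. We can restore closure by first covering the strings that are slightly longer.

\begin{theorem}\label{th:k}
Given $S$ and $k$, we can compute in polynomial time a $k$-attractor of size $\bigO(\gf_{5k})\subseteq\bigO(\gamma^*_{5k})$. The hidden constant is absolute.
\end{theorem}
\begin{proof}
Let $x$ be a minimum fractional $5k$-attractor. Let $\Gamma$ be the set of multiples of $k$ that lie in the leftmost occurrence of some substring with length in $(k..2k]$. Then $\Gamma$ covers all substrings with these lengths.

Take $p\in\Gamma$ with $3k\leq p\leq n-3k+1$; this excludes at most five elements. Each of the $k$ intervals of length $5k$ that start in $(p-3k..p-2k]$ contains a leftmost occurrence, so it is itself a leftmost occurrence. Different values of $p$ give different intervals, and thus $|\Gamma|\leq d_{5k}/k+5$. A position covers at most $5k$ strings of length $5k$, so $d_{5k}\leq5k|x|$. Since $|x|\geq1$, we get $|\Gamma|\leq10|x|$.

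Add to $\Gamma$ the positions given by Lemma~\ref{lem:sliding}, and let $\Y$ be the set of uncovered substrings of length at most $k$. The union of two intersecting occurrences of members of $\Y$ is uncovered and shorter than $2k$, so its length is at most $k$. Hence $\Y$ is closed, and Lemma~\ref{lem:all} covers it with $\bigO(|x|)$ further positions.
\end{proof}

\appendix
\section{Appendix}

If $y$ has smallest period $\pi$, its \emph{root} is the lexicographically least rotation $u$ of $y[1..\pi]$. The root is primitive, and $y$ is a substring of $u^\infty=uuu\cdots$. A \emph{$u$-run} is a maximal interval of $S$ that spells a substring of $u^\infty$. Two distinct $u$-runs share fewer than $|u|$ positions. By~\cite{FW65}, if $u\neq v$ are roots, then $u^\infty$ and $v^\infty$ have no common substring of length $|u|+|v|$.

\begin{proof}[Proof of Lemma~\ref{lem:sliding}]
Let $y$ be sliding, with root $u$. Among ten occurrences that share a position, some five start within distance $|y|/2$ of one another. Their distances are periods of $y$, hence multiples of $|u|$ by~\cite{FW65}. It follows that $|y|\geq8|u|$, and that $S$ contains a substring of $u^\infty$ of length $|y|+4|u|$.

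For each root $u$ of a sliding string of length at most $k$, let $L_u$ be the greatest length of such a string. Create a request whose hull $H_u$ is the prefix of $u^\infty$ of length $L_u+|u|$ and whose window is $[\,|u|\,..\,8|u|\,]$. Each of these sliding strings occurs in $H_u$ starting at one of the first $|u|$ positions, so it is served. By Lemma~\ref{lem:chains}, it remains to show that every antichain has size at most $10|x|$. Let $A$ be the set of roots of an antichain.

For distinct $u,v\in A$, the string $H_u$ is not a substring of $v^\infty$. Otherwise $9|u|\leq|H_u|<|u|+|v|$, so $|H_u|<2|v|$ and $H_u$ occurs inside the window of $H_v$. For $u\in A$, call a $u$-run \emph{long} if its length is at least $L_u+3|u|\geq11|u|$. A long $u$-run contains $H_u$. Hence no long run is contained in another one.

For $u\in A$, consider the $|u|$ distinct substrings of $u^\infty$ of length $L_u+3|u|\leq2k$. They all occur in $S$, and only inside long $u$-runs. For a long $u$-run $R=[b..e]$ and $p\in R$, the fraction of these strings that have an occurrence in $R$ containing $p$ is at most
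\[
\varphi(R,p)=\min\Bigl\{1,\ \frac{p-b+1}{|u|},\ \frac{e-p+1}{|u|}\Bigr\}.
\]
Averaging their covering constraints and summing over $u\in A$, we obtain
\[
|A|\leq\sum_px_p\sum_{\text{long }R\ni p}\varphi(R,p).
\]

Fix $p$, and let $R_1,R_2,\dots$ be the long runs that contain $p$ and satisfy $p-b\leq e-p$. Since they are not nested, we can list them so that both endpoints increase. Let $\pi_i$ be the length of the root of $R_i$. Then $|R_i|/2\leq|R_i\cap R_{i+1}|<\pi_i+\pi_{i+1}$. With $|R_i|\geq11\pi_i$, this gives $\pi_{i+1}>0.4\,|R_i|>4\pi_i$. Also $\varphi(R_i,p)\leq|R_1|/\pi_i$, because $R_i$ starts inside $R_1$. Therefore
\[
\sum_i\varphi(R_i,p)\leq1+2.5\,\bigl(1+\tfrac14+\tfrac1{16}+\cdots\bigr)<5.
\]
The other long runs containing $p$ are symmetric, and so $|A|\leq10|x|$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:order}]
The class of a light string is determined by an index, a direction, the parity of a level, and a colour. We define these in turn. All of them, and the resulting orders, are computable in polynomial time.

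\smallskip\noindent\textbf{Index and direction.} Let $y=[s..e]$ be light. Put $z_0=s$, and for $1\leq i\leq2001$ let $z_i$ be the first position with $\mu_y([s..z_i])\geq i/2001$. Since $\sum_{i=1}^{2000}(z_{i+1}-z_{i-1})\leq2|y|$, some $i\in[1..2000]$ has $z_{i+1}-z_{i-1}\leq|y|/1000$. Fix such an $i$ as the \emph{index} of $y$, and call $z=z_i$ the \emph{pivot}.

Let $y'$ be close to $y$, with the same index and with pivot $z'$. Both $\mu_y$ and $\mu_{y'}$ dominate the restriction of $\mu_{y\cup y'}$ to $y\cap y'$, and each exceeds it by at most $45\eps$ in total. Their prefix sums thus differ by at most $45\eps<1/2001$, which gives $z'\in[z_{i-1}..z_{i+1}]$. Exchanging the roles of the two strings, we obtain
\begin{equation}\label{eq:pivot}
|z-z'|\leq\min(|y|,|y'|)/1000.
\end{equation}
This is the only property of pivots that we use, and it is preserved by reversal. Separate the strings according to whether $e-z+1\geq|y|/2$, and reverse the instance for those that fail the test. We may then assume that this inequality always holds.

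\smallskip\noindent\textbf{Level.} Let $K(y)=[s..g]$ and $D=g-z+1\geq|y|/2$. The \emph{level} of $y$ is $\lambda=\lfloor\log_{1.01}D\rfloor$. We separate even and odd levels, and order each class primarily by decreasing level. For close $y,y'$ in the same class, \eqref{eq:pivot} gives
\[
|(g'-g)-(D'-D)|\leq\min(D,D')/500.
\]
If $y'$ has the higher level, then $D'>1.01D$ and so $g'>g$. Hence eleven strings that violate the lemma must have the same level $\lambda$.

Let $L=\lceil1.01^\lambda\rceil$, so that $L\leq D$ throughout this level. Close strings of the level satisfy $|g'-g|<0.01L+1.01L/500<L/80$. If $L\leq80$, then $g'=g$; we give all these strings colour $1$ and order them arbitrarily. Otherwise put $m=\lfloor L/20\rfloor$, and note that $|g'-g|\leq m$.

\smallskip\noindent\textbf{Colour.} Let $Q(y)$ be the suffix of $K(y)$ of length $L$. Give $y$ colour $0$ if $Q(y)$ has a period smaller than $2m$. Otherwise, consider the substrings of length $4m$ that start at the first $2m$ positions of $Q(y)$, and take the lexicographically least one, leftmost in case of ties. Give $y$ colour $1$ if it starts in $[1..m]$, and colour $2$ if it starts in $(m..2m]$.

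\smallskip\noindent\textbf{Ordering colours $1$ and $2$.} Form a digraph on the strings $Q(y)$ of one class and level. It has an arc $Q\to Q'$ whenever $Q[d+1..L]=Q'[1..L-d]$ for some $d\in[1..m]$. We claim that it is acyclic.

Repeating a cycle gives a two-way infinite periodic word $Z$, in which the strings of the cycle occur with consecutive starts at most $m$ apart. Let $V$ be the least substring of $Z$ of length $4m$. An occurrence of $V$ starts at an offset in $[1..m]$ of one of these strings, so their common colour is $1$. Each occurrence of $V$ also starts at an offset in $(m..2m]$ of one of them. As that string has colour $1$, another occurrence of $V$ starts fewer than $2m$ positions earlier. So consecutive occurrences of $V$ in $Z$ are less than $2m$ apart. By~\cite{FW65}, their distances are multiples of the smallest period $\pi<2m$ of $V$. Then $Z$ has period $\pi$ and the colour is $0$, a contradiction.

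Order the level so that $y'$ precedes $y$ whenever $Q(y)\to Q(y')$. If $y,y'$ are close and $g<g'$, this arc is present. So not even two strings listed in order can have increasing values of $g$.

\smallskip\noindent\textbf{Ordering colour $0$.} Let $u$ be the root of $Q(y)$. In the longest suffix of $K(y)$ that is a substring of $u^\infty$, let $\rho$ be the start of the first occurrence of $u$. Order the level by non-increasing $g-\rho$, a quantity that depends only on the string $K(y)$ and on $L$.

Suppose that $y_1,\dots,y_{11}$ violate the lemma. The intervals $Q(y_i)$ pairwise share at least $L-m>4m$ positions. They therefore have the same root $u$, with $|u|<2m\leq L/10$, and lie in the same $u$-run $R$. Since $g_i$ increases and $g_i-\rho_i$ does not, the positions $\rho_i$ strictly increase. Each is the start of an occurrence of $u$ in $R$, so $\rho_{11}\geq\rho_1+10|u|$.

By the choice of $\rho_{11}$, the interval $K(y_{11})\cap R$ starts after $\rho_{11}-|u|\geq\rho_1+9|u|$. Thus $K(y_{11})$ lies entirely in $R$, and so do its translates by $-|u|,\dots,-9|u|$. These ten occurrences share a position, since $|K(y_{11})|\geq L>9|u|$. So $K(y_{11})\in\Y$ is sliding, a contradiction.
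\end{proof}

\end{document}
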